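\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{asm}{Assumption}[section]
\newtheorem{dfn}{Definition}[section]
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\E{\mathbb{E}}
\def\C{\mathbb{C}}
\def\gM{\mathcal{M}}
\def\gG{\mathcal{G}}
\def\gY{\mathcal{Y}}
\def\gO{\mathcal{O}}
\def\eps{\epsilon}

\title{Anchored Newton Steps Compute Fuglede--Kadison Determinants\\ over Free Groups in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Fuglede--Kadison determinant of a matrix over the rational group ring of a free group can be computed to $b$ bits in deterministic time polynomial in $b$ and the input size $S$. The same holds for matrices of polynomials in free semicircular variables. No invertibility or spectral gap is assumed. The algorithm applies an anchored Newton method to a Dyson equation. Its guarantee rests on a new effective Novikov--Shubin bound: the singular values in $(0,\sigma]$ have total mass at most $2^{\poly(S)}\sigma^{1/(8S^2+16)}$.
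\end{abstract}

\section{Introduction}

Let $P$ be an $n\times n$ matrix over the group ring of a free group, or a matrix of polynomials in free semicircular variables. We study the complexity of computing its \emph{Fuglede--Kadison determinant} \cite{FK,Luck},
\begin{equation}\label{eq:det}
\log\det P=\int_{(0,\infty)}\log\sigma\;dF_P(\sigma),\qquad F_P(\sigma)=\Tr \mathbf 1_{[0,\sigma]}(|P|),
\end{equation}
where $\Tr$ is the von Neumann trace. This is the noncommutative Mahler measure, and $L^2$-torsion is built from it. The tree entropy of the universal cover of a finite graph and the logarithmic potential of the Brown measure of a free polynomial are special cases. Closed forms are rare: the value for $1+u_1+\dots+u_k$, with free generators $u_j$, is a recent theorem \cite{BenAribi}.

The classical method is L\"uck's \textit{series of traces of powers} \cite[Section 3.7]{Luck}. It converges at a polynomial rate if $F_P(\sigma)-F_P(0)\le C\sigma^\beta$. Such constants $C,\beta>0$ exist in our setting because Cauchy transforms are algebraic \cite{Sauer,SS}, and a bound of this kind makes the limit a computable real \cite{LU}. This does not give an efficient algorithm. Already for $P=1-u_1$, the series needs exponentially many terms in the number of bits. Moreover, the degree bounds that elimination gives for the algebraic equations are exponential in the size of $P$.

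A second method uses the \textit{Dyson equation}, a quadratic matrix equation that determines the regularized quantity $\frac12\Tr\log(P^*P+\eta^2)$. For homogeneous linear pencils in semicirculars, it identifies the determinant with a capacity \cite{MS}, to which operator scaling applies \cite{GGOW,AGLOW}. For pencils with a constant term, Kargin \cite{Kargin} proved a variational formula. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} gave a procedure for arbitrary semicircular polynomials, with a guarantee of convergence as $\eta\downarrow0$. Two obstacles separate such a procedure from a polynomial-time algorithm, and Hoffmann, Mai and Speicher \cite[Section 2]{HMS} point out both. First, the known bounds for the usual fixed-point iteration are exponential in $\log(1/\eta)$. Second, choosing $\eta$ requires general estimates on $C$ and $\beta$, which they leave open. Exact exponents are known in special cases, such as variance profiles \cite{KR}. For scalar self-adjoint polynomials, \cite{BM} gives an explicit exponent that is exponentially small in the degree.

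This note removes both obstacles and gives, to our knowledge, the first polynomial-time algorithm for \eqref{eq:det}. For the first obstacle, we add an anchoring term to the Dyson equation and shrink it geometrically, with one Newton step per level. The second is the main difficulty. \textit{We show that a little free circular noise lifts the small singular values of any operator, yet barely raises the determinant of ours. Hence there were few small singular values to begin with.} Regularization by circular noise goes back to \'Sniady \cite{Sniady}. In the semicircular case, one step uses the holomorphic rotation of \cite{CKMYZ}.

\paragraph{AI Usage.} This note was written by an AI system. Its proofs have not been checked by a human or by a proof assistant.

\paragraph{Notations.} We write $(\gM,\tau)$ for a von Neumann algebra with a faithful normal tracial state, enlarged by free products when needed. On $M_n(\gM)$, we put $\E={\rm id}\otimes\tau$ and let $\Tr$ be the matrix trace composed with $\E$, so that $\Tr I=n$. We identify $x\in\gM$ with $I\otimes x$. Norms are operator norms, $\re Z=(Z+Z^*)/2$, and ``free'' means $*$-free. Semicircular and circular elements have variance $1$ and norm $2$. A \emph{system} of them is a free family. The letter $K$ denotes a bound of the form $2^{\poly(S)}$, for a universal polynomial that may change from line to line.

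\section{Preliminaries}

\subsection{Main Assumptions}

\begin{asm}\label{asm:model}
The generators $x_1,\dots,x_k$ are of one of two kinds. In the \emph{group model}, they are free Haar unitaries $u_1,\dots,u_k$, that is, the generators of a free group in its regular representation, and the letters are the $u_j^{\pm1}$. In the \emph{semicircular model}, they form a semicircular system $s_1,\dots,s_k$, and the letters are the $s_j$.
\end{asm}

\begin{asm}\label{asm:input}
The $n\times n$ matrix $P$ is given as a list of terms. Each term consists of a position, a coefficient in $\mathbb Q[i]$ written in binary, and a word written letter by letter. We let $S$ be $n+k$ plus the bit length of the list, and $d\le S$ be $n$ plus the total length of the words.
\end{asm}

Rectangular matrices can be padded with zeros. Polynomials in circular elements and their adjoints are also covered, since $\frac{1+i}{2}(s_1+is_2)$ is circular.

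\begin{prop}[Strong Atiyah property \cite{Linnell,SS}]\label{prop:atiyah}
In both models, the kernel dimension $F_P(0)$ is an integer.
\end{prop}

\subsection{Regularized Determinants}

\begin{dfn}
For $Z\in M_n(\gM)$ and $\eta>0$, we define
\[
\ell_\eta(Z)=\tfrac12\Tr\log(Z^*Z+\eta^2),\qquad \theta_\eta(Z)=\eta\,\partial_\eta\ell_\eta(Z)=\eta^2\Tr(Z^*Z+\eta^2)^{-1}.
\]
We also put $\ell_0(Z)=\lim_{\eta\downarrow0}\ell_\eta(Z)\in[-\infty,\infty)$.
\end{dfn}

These quantities depend only on $F_Z$. We use two standard properties of singular values \cite{FackKosaki}:
\begin{equation}\label{eq:sv}
F_Z=F_{Z^*},\qquad F_Z(\sigma)\le F_{XZY}(\|X\|\,\|Y\|\,\sigma).
\end{equation}
The next lemma is a form of Brown's subharmonicity theorem \cite{Brown}.

\begin{lem}\label{lem:subharmonic}
If $Z(\zeta)$ is holomorphic and $\eta>0$, then $\ell_\eta(Z(\zeta))$ is subharmonic. Consequently, for all $\eta\ge0$:
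\begin{enumerate}
\item If $Z$ is holomorphic near the closed unit disc and $F_{Z(\zeta)}$ is the same for all $|\zeta|=1$, then $\ell_\eta(Z(0))\le\ell_\eta(Z(1))$.
\item If $Z,Z_j\in M_n(\gM)$ and $(c_j)$ is a circular system free from $\gM$, then $\ell_\eta(Z)\le\ell_\eta(Z+\sum_jZ_jc_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Differentiation gives $\partial\bar\partial\,\ell_\eta(Z)=\frac{\eta^2}{2}\Tr[(Z^*Z+\eta^2)^{-1}Z'^*(ZZ^*+\eta^2)^{-1}Z']\ge0$. Part 1 is the mean value inequality, followed by a limit if $\eta=0$. Part 2 is part 1 for $Z+\zeta\sum_jZ_jc_j$.
\end{proof}

\subsection{Linear Pencils}

We reduce to degree one by Higman's linearization \cite{Higman}. Appendix \ref{app:lin} proves the version we need.

\begin{lem}\label{lem:lin}
One can compute in polynomial time a $d\times d$ pencil $L=A_0+\sum_{j=1}^kA_j\otimes x_j$ over $\mathbb Q[i]$ such that $L=E_1(P\oplus I)E_2$ with $\|E_1^{\pm1}\|,\|E_2^{\pm1}\|\le K$. If $P$ is invertible, then $P^{-1}$ is the upper left block of $L^{-1}$.
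\end{lem}

For a tuple $z=(z_0,\dots,z_k)$, we write $A(z)=\sum_{j=0}^kA_j\otimes z_j$ for the homogenized pencil. We call $A$ \emph{full} if $\dim\sum_jA_jU\ge\dim U$ for every subspace $U\subseteq\C^d$. If $L$ is injective, then $A$ is full, because $L$ maps $U\otimes L^2(\gM)$ into a module of von Neumann dimension $\dim\sum_jA_jU$.

\begin{prop}[Derksen--Makam \cite{DM}; see also \cite{GGOW}]\label{prop:DM}
If $A$ is full, there is a tuple $Y$ of complex $d\times d$ matrices for which $A(Y)$ is invertible.
\end{prop}

\subsection{Dyson Equations and Circular Systems}

\begin{prop}[Helton--Rashidi Far--Speicher \cite{HRS}]\label{prop:HRS}
Let $\Phi$ be a positive linear map on $M_N(\C)$ and let $\re V\succ0$. Then
\begin{equation}\label{eq:dyson}
(V+\Phi(W))\,W=I
\end{equation}
has exactly one solution $W(V)$ with $\re W\succ0$. It is the limit of the iteration $W\leftarrow(V+\Phi(W))^{-1}$ started at $I$.
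\end{prop}

The iterates are holomorphic in $V$ and, after the first step, bounded by $\|(\re V)^{-1}\|$. By Vitali's theorem, $W(V)$ is holomorphic and satisfies the same bound.

\begin{prop}[Operator-valued semicircular calculus \cite{Speicher,MingoSpeicher}]\label{prop:free}
Let $(s_j)$ be a semicircular system and $(c_j)$ a circular system, each free from $\gM$.
\begin{enumerate}
\item Let $H=H_0+\sum_jH_j\otimes s_j$, with self-adjoint $H_0\in M_N(\gM)$ and $H_j\in M_N(\C)$. Put $\Phi(W)=\sum_{j\ge1}H_jWH_j$. For $\eta>0$, the matrix $W=\E(\eta+iH)^{-1}$ satisfies $W=\E(\eta+iH_0+\Phi(W))^{-1}$.
\item For a matrix $T$ over $\gM$, the joint $*$-distribution of $\gM$ and the elements $(Tc)_j=\sum_lT_{jl}c_l$ depends only on $TT^*$. For a unitary $u\in\gM$, the $c_ju$ form a circular system free from $\gM$.
\item If the $c_j/\sqrt d$ are arranged, without repetition, as the entries of several $d\times d$ matrices, then these matrices form a circular system free from $I_d\otimes\gM$ for the normalized trace.
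\end{enumerate}
\end{prop}

Part 1 is subordination. Parts 2 and 3 are instances of the $\gM$-valued Wick formula, by which covariances determine all mixed moments. For $z=Tc$ and $y\in\gM$, the conditional expectations of $z_jyz_l^*$ and $z_j^*yz_l$ onto $\gM$ are $\tau(y)(TT^*)_{jl}$ and $\tau(y(TT^*)_{lj})$, and that of $z_jyz_l$ is zero.

\section{Main Result}

Our main theorem holds in the Turing model. The number of generators, the matrix size and the degree are all part of the input.

\begin{thm}\label{thm:main}
Under Assumptions \ref{asm:model} and \ref{asm:input}, there is a deterministic algorithm (Algorithm \ref{alg:det}) that, given $P$ and $b$, returns the integer $F_P(0)$ and a rational number within $2^{-b}$ of $\log\det P$ in time $\poly(S,b)$. If $P=P^*$, then $\Tr\mathbf 1_{(-\infty,0]}(P)$ can be computed to the same accuracy in time $\poly(S,b)$.
\end{thm}

By shifting $P$, the last statement gives the spectral distribution function at any rational point. This includes the integrated density of states of periodic operators on universal covering trees \cite{ABS}. The key estimate is the following.

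\begin{thm}\label{thm:NS}
Under Assumptions \ref{asm:model} and \ref{asm:input}, for all $\sigma>0$,
\[
F_P(\sigma)-F_P(0)\le 2^{\poly(S)}\,\sigma^{\beta},\qquad \beta=\frac1{8d^2+16}.
\]
\end{thm}

In particular, this supplies the general regularity estimates left open in \cite{HMS}. The example $P=s_1^{d-1}$ shows that $\beta$ cannot exceed $1/(d-1)$. Thus the polynomial dependence on $d$ is necessary, although we do not determine its degree.

\section{Anchored Newton Achieves Polynomial Time for $\eta>0$}

In this section, we compute $\ell_\eta(P)$ in time polynomial in $\log(1/\eta)$. An inner loop solves \eqref{eq:dyson}, and an outer loop integrates the resulting resolvent traces.

\subsection{Inner Loop: Solving the Dyson Equation}

We anchor \eqref{eq:dyson} at the origin with a coefficient $t\ge0$:
\[
\gG_t(W)=(V+\Phi(W))W-I+tW,\qquad W^\star_t=W(V+t).
\]
Anchoring goes back to Halpern \cite{Halpern}. As in the anchored tensor method of Chen et al.\ \cite{Chen} for monotone operators, we take one step per value of $t$ and keep every step in the region of local superlinear convergence. Here the path $W_t^\star$ is holomorphic, so the classical extrapolation predictor \cite{AG} lets $t$ decrease geometrically. Chains of Newton basins were used for scalar free convolutions in \cite{CDK}.

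\begin{algorithm}[htbp]
\caption{\textsf{Anchored-Newton}$(V,\Phi,m)$}\label{alg:newton}
\begin{algorithmic}[1]
\State Set $t_j=16^m(1+\frac1{8m})^{-j}$ and $W_{1-m}=\dots=W_0=0$
\For{$j=1,2,\dots$}
\State Extrapolate $\bar W_j=\sum_{r=1}^m(-1)^{r+1}\binom mr W_{j-r}$
\State Let $W_j$ be $\bar W_j-\gG_{t_j}'(\bar W_j)^{-1}[\gG_{t_j}(\bar W_j)]$, rounded with norm error at most $\frac12 16^{-m}$
\State \textbf{if} $t_j\le16^{-m}$ \textbf{then return} $W_j$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lem}\label{lem:newton}
Let $\Lambda\ge\max\{1,\|V\|,\|\Phi\|\}$, $\re V\succeq\Lambda^{-1}$ and $0<\eps\le1$. Let $m$ be the least integer with $4^m\ge192\Lambda^7/\eps$. Then Algorithm \ref{alg:newton} returns a matrix within $\eps$ of $W(V)$ after $\gO(m^2)$ steps. For data over $\mathbb Q[i]$, its running time is polynomial in $m$ and the length of the data.
\end{lem}

\begin{proof}
We first analyze one Newton step. Put $\rho=\Lambda^{-1}+t$. The map $W(\cdot)$ is bounded by $2/\rho$ within distance $\rho/2$ of $V+t$. By Cauchy's estimate, its derivative $\dot W$ at $V+t$ in a direction $U$ satisfies
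\begin{equation}\label{eq:cauchy}
\|\dot W\|\le4\|U\|/\rho^2.
\end{equation}
Differentiating \eqref{eq:dyson} gives $\gG_t'(W_t^\star)[\dot W]=-UW_t^\star$. Since $\|(W_t^\star)^{-1}\|\le2\Lambda^2+t$, the map $\gG_t'(W_t^\star)$ is onto, hence invertible, and
\[
\|\gG_t'(W_t^\star)^{-1}\|\le4(2\Lambda^2+t)/\rho^2\le12\Lambda^4.
\]
The derivative $\gG_t'$ is $2\Lambda$-Lipschitz. So if $\Delta=W-W_t^\star$ has norm at most $1/(48\Lambda^5)$, then $\|\gG_t'(W)^{-1}\|\le24\Lambda^4$. As $\gG_t$ is quadratic, the Newton update $W^+$ then satisfies
\begin{equation}\label{eq:local}
\|W^+-W_t^\star\|=\|\gG_t'(W)^{-1}[\Phi(\Delta)\Delta]\|\le24\Lambda^5\|\Delta\|^2.
\end{equation}

Next, we prove by induction that $\|W_j-W^\star_{t_j}\|\le16^{-m}$. For $j\le0$, this follows from $\|W_t^\star\|\le1/t$. The function $y\mapsto W(V+e^y)$ is holomorphic and bounded by $\Lambda$ on $|\im y|<\pi/2$, so its $m$th derivative is at most $\Lambda\,m!$ on the real line. The points $\log t_j$ are equally spaced with step $h\le1/(8m)$. Hence the $m$th finite differences of $W^\star_{t_j}$ are at most $\Lambda\,m!\,h^m\le\Lambda8^{-m}$, and
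\[
\|\bar W_j-W^\star_{t_j}\|\le2^m16^{-m}+\Lambda8^{-m}\le2\Lambda8^{-m}\le1/(48\Lambda^5).
\]
By \eqref{eq:local}, the error before rounding is at most $96\Lambda^764^{-m}\le\frac1216^{-m}$, which closes the induction.

The loop ends after $\gO(m^2)$ steps. By \eqref{eq:cauchy}, the output is within $(1+4\Lambda^2)16^{-m}\le\eps$ of $W(V)$. The rounded iterates have $\gO(m+\log N)$ bits per entry, and each step solves one linear system with $N^2$ unknowns and coefficients of polynomial length.
\end{proof}

\begin{lem}\label{lem:inverse}
Given an invertible $P$ and an integer $\kappa\ge\|P^{-1}\|$, one can compute $\Tr P^{-1}$ within $2^{-b}$ in time $\poly(S,\log\kappa,b)$.
\end{lem}

\begin{proof}
Take $L$ from Lemma \ref{lem:lin} and let $H=\left(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\right)$. Then $P^{-1}$ is a block of $H^{-1}$, and $\|H^{-1}\|\le K\kappa$. Since $\|i(\eta+iH)^{-1}-H^{-1}\|\le\eta\|H^{-1}\|^2$, it suffices to approximate $\E(\eta+iH)^{-1}$ for one $\eta=2^{-\poly(S,\log\kappa,b)}$.

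In the semicircular model, Proposition \ref{prop:free} (part 1) shows that this matrix solves \eqref{eq:dyson} with $V=\eta+iH_0$, where $H_0$ is the constant term of $H$.

In the group model, $H$ acts on the Cayley tree by $(H\psi)(g)=H_0\psi(g)+\sum_aH_a\psi(ga)$, where $a$ runs over the letters and $H_{a^{-1}}=H_a^*$. Restrict $\eta+iH$ to the reduced words that begin with $a$, and let $W_a$ be the block of the inverse at the vertex $a$. Put $W_e=\E(\eta+iH)^{-1}$, where $e$ is the identity element. Schur complements give the usual tree recursion (cf.\ \cite{ABS}),
\[
W_a^{-1}=\eta+iH_0+\sum_{\text{letters }a'\ne a^{-1}}H_{a'}W_{a'}H_{a'}^*,\qquad a\text{ a letter or }a=e.
\]
This is \eqref{eq:dyson} for the block diagonal matrix $\bigoplus_aW_a$, with a completely positive $\Phi$.

In both cases, the solution in question has positive definite real part, so it equals $W(V)$. Lemma \ref{lem:newton} applies with $\Lambda=K/\eta$.
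\end{proof}

\subsection{Outer Loop: Integrating the Resolvent}

For $P=P^*$ and $y>0$, let $\Psi_P(y)=\Tr\log(y+iP)$, with the principal branch. Its real part is $\ell_y(P)$, and its imaginary part is $\Tr\arctan(P/y)$.

\begin{thm}\label{thm:regularized}
For $\eta=2^{-q}$ with $q\in\mathbb N$, one can compute $\ell_\eta(P)$ within $2^{-b}$ in time $\poly(S,q,b)$. If $P=P^*$, the same holds for $\Psi_P(\eta)$.
\end{thm}

\begin{proof}
Replacing $P$ by $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$ doubles $\ell_\eta$, so it suffices to prove the second statement. Let $y_j=\eta(3/2)^j$. We have $|\Psi_P(y)-n\log y|\le n\|P\|/y$, which is at most $2^{-b-2}$ at $y=y_J$ for some $J=\poly(S,q,b)$. It remains to integrate $\psi(y)=\Psi_P'(y)=\Tr(y+iP)^{-1}$ over the $J$ intervals $[y_j,y_{j+1}]$.

On each interval, we interpolate $\psi$ at $m$ equally spaced nodes. Since $|\psi^{(m)}(y)|\le n\,m!/y^{m+1}$, the interpolation error is at most $n\,y_j^{-m-1}(y_j/2)^m$, and its integral is at most $n2^{-m}$. Take $m=b+2+\lceil\log_2(nJ)\rceil$. The nodes and the quadrature weights are rationals computable in polynomial time. Therefore, polynomially many bits of each value of $\psi$ suffice. Lemma \ref{lem:inverse} provides them with $\kappa=2^q$.
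\end{proof}

\section{Extending the Result to $\eta=0$}

We now prove Theorem \ref{thm:NS}, which tells us how small $\eta$ must be. In Sections \ref{sec:lift} and \ref{sec:cost}, $L$ is an injective $d\times d$ pencil with coefficients in $\mathbb Z[i]$ of modulus at most $K$. Its homogenization $A$ is then full. We let $c=(c_0,\dots,c_k)$ be a circular system free from $\gM$, and we bound $\ell_0(B+\eps A(c))$ from both sides for an operator $B$ with the same singular values as $L$.

\subsection{Circular Noise Lifts Small Singular Values}\label{sec:lift}

We start with a single circular element. The same element is added at every diagonal position, and nothing is assumed about $B$ except a norm bound.

\begin{lem}\label{lem:smallball}
Let $B\in M_N(\gM)$, let $\Lambda\ge\max\{1,\|B\|\}$, and let $z$ be a circular element free from $\gM$. Then, for all $\eta>0$,
\[
\theta_\eta(B+I_N\otimes z)\le12N\Lambda^{1/2}\,\eta^{1/(4N+8)}.
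\]
\end{lem}

The proof is in Appendix \ref{app:smallball}. It rescales $B$ by a block of the averaged resolvent and cuts at a gap in the spectrum of that block. The rescaled operator is almost triangular across the cut, and a trace identity on the upper block bounds $\theta_\eta$. Proposition \ref{prop:DM} transfers the estimate to full pencils.

\begin{lem}\label{lem:lower}
Let $B\in M_d(\gM)$ satisfy $\|B\|\le K$, and let $\alpha=1/(4d^2+8)$. For $\eta>0$ and $0<\eps\le1$,
\[
\ell_\eta(B)\le\ell_0(B+\eps A(c))+K\eta^\alpha/\eps.
\]
\end{lem}

\begin{proof}
Put $N=d^2$. By Proposition \ref{prop:DM}, the ordinary determinant of $A(Y)$ is a nonzero polynomial of degree $N$ in the entries of $Y$. So it is nonzero for some $Y$ with entries in $\{0,\dots,N\}$. Being a Gaussian integer, it has modulus at least $1$, whence $\|A(Y)^{-1}\|\le\|A(Y)\|^{N-1}\le K$. Let $\nu$ be the Euclidean norm of the vector of all entries of $Y$, and put $M=A(Y)/(\nu\sqrt d)$. Then $\|M^{-1}\|\le K$.

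Let $C_0,\dots,C_k$ be $d\times d$ matrices with entries $c_{j,ab}/\sqrt d$, taken from a circular system free from $\gM$. Let $B'\in M_N(\gM)$ arise from $B$ by replacing each entry $y$ with $I_d\otimes y$. By Proposition \ref{prop:free} (part 3),
\[
d\,\ell_0(B+\eps A(c))=\ell_0(B'+\eps A(C)).
\]
Make an orthogonal change of the variables $c_{j,ab}$ whose first new variable is $z=\nu^{-1}\sum_{j,a,b}(Y_j)_{ab}c_{j,ab}$. The new variables again form a circular system, and $A(C)$ is $M\otimes z$ plus terms linear in the others. Lemma \ref{lem:subharmonic} (part 2), applied twice, shows that $Z=B'+\eps M\otimes z$ satisfies
\[
\ell_0(Z)\le d\,\ell_0(B+\eps A(c)),\qquad d\,\ell_\eta(B)\le\ell_\eta(Z).
\]
Finally, write $Z=\eps M(B''+I_N\otimes z)$, where $\|B''\|\le K/\eps$. By \eqref{eq:sv} and Lemma \ref{lem:smallball},
\[
\theta_y(Z)\le\theta_{Ky/\eps}(B''+I_N\otimes z)\le12N(K/\eps)^{1/2+\alpha}y^\alpha\le12NKy^\alpha/\eps.
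\]
Integrating against $dy/y$ over $(0,\eta]$ gives $\ell_\eta(Z)\le\ell_0(Z)+K\eta^\alpha/\eps$, with a larger $K$.
\end{proof}

\subsection{Circular Noise Barely Raises the Determinant}\label{sec:cost}

The upper bound uses the distribution of the generators. We first show that a Haar unitary absorbs noise at the price of a small dilation.

\begin{lem}\label{lem:haar}
Let $\gM$, a Haar unitary $u$ and a circular element $z$ be free. For $Z_0,Z_1\in M_d(\gM)$ and $\delta>0$,
\[
\ell_0\Big(Z_0+Z_1\frac{u+\delta z}{1+3\delta}\Big)\le\ell_0(Z_0+Z_1u).
\]
\end{lem}

\begin{proof}
Put $y=(u+\delta z)/(1+3\delta)$, so that $\|y\|<1$. Let $w$ be a further free Haar unitary, and consider the operator M\"obius map \cite{Harris}
\[
v(\zeta)=(1-yy^*)^{-1/2}(\zeta w+y)(1+\zeta y^*w)^{-1}(1-y^*y)^{1/2}.
\]
It is holomorphic near the closed unit disc, and $v(0)=y$. Expanding both products shows that, for every $x$,
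\[
(1+y^*x)^*(1-y^*y)^{-1}(1+y^*x)-(x+y)^*(1-yy^*)^{-1}(x+y)=1-x^*x.
\]
Let $|\zeta|=1$ and $x=\zeta w$. Then $v(\zeta)$ is an isometry in a finite algebra, hence a unitary. Multiplying $y$ and $w$ by a common unimodular scalar preserves their joint $*$-distribution and multiplies $v(\zeta)$ by that scalar. So $v(\zeta)$ is a Haar unitary, and it is free from $\gM$. Now apply Lemma \ref{lem:subharmonic} (part 1) to $Z_0+Z_1v(\zeta)$.
\end{proof}

\begin{lem}\label{lem:upper}
Let $u_0$ be a Haar unitary free from the generators, let $\gM$ be generated by $u_0,x_1,\dots,x_k$, and put $B=Lu_0$. In both models, for $0<\eps\le1/(3k)$,
\[
\ell_0(B+\eps A(c))\le\ell_0(B)+K\eps.
\]
\end{lem}

\begin{proof}
\emph{Group model.} We have $B=A(v)$, where $v=(u_0,u_1u_0,\dots,u_ku_0)$ is again a tuple of free Haar unitaries. Apply Lemma \ref{lem:haar} to each variable in turn. This gives $\ell_0(A(v+\eps c))\le\ell_0(A(v))+d\log(1+3\eps)$.

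\emph{Semicircular model.} Write $L(x)$ for the pencil evaluated at a $k$-tuple $x$, and let $0<\delta\le\lambda$. Multiplying by $u_0$ and using Proposition \ref{prop:free} (part 2), we get
\[
\ell_0(L(s+\lambda c))=\ell_0\Big(L(s)u_0+\lambda\sum_{j\ge1}A_j\otimes c_j\Big).
\]
On the right, replace $u_0$ by $(u_0+\delta c_0)/(1+3\delta)$ using Lemma \ref{lem:haar}, and multiply the operator by $1+3\delta$. Then lower the coefficient $\lambda(1+3\delta)$ to $\delta$, by splitting each $c_j$ with $j\ge1$ into two free circular parts and using Lemma \ref{lem:subharmonic} (part 2). We obtain
\[
\ell_0(B+\delta A(Tc))\le\ell_0(L(s+\lambda c))+3d\delta,\qquad (Tc)_0=c_0,\quad(Tc)_j=s_jc_0+c_j.
\]
Here $\|T^{-1}\|\le1+2\sqrt k\le3k$. By Proposition \ref{prop:free} (part 2), we may replace $Tc$ by $c/(3k)+(TT^*-(3k)^{-2})^{1/2}c'$ for a further free circular system $c'$. Deleting $c'$ by Lemma \ref{lem:subharmonic} (part 2) gives
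\begin{equation}\label{eq:homogenize}
\ell_0\Big(B+\frac{\delta}{3k}A(c)\Big)\le\ell_0(L(s+\lambda c))+3d\delta.
\end{equation}

To bound the right side, we use the rotation argument of \cite{CKMYZ}. Let $s'$ be a free copy of $s$. For $\eta>0$, the function $\zeta\mapsto\ell_\eta(L(s\cos\zeta+s'\sin\zeta))$ is subharmonic. It is invariant under real translations, because the distribution of $(s,s')$ is invariant under rotations. Hence it is a convex function $f_\eta$ of $\im\zeta$. At $\zeta=i\delta$, the tuple has the $*$-distribution of $s+\lambda c$ with $\lambda=\sqrt2\sinh\delta\ge\delta$. Thus the right side of \eqref{eq:homogenize} is at most $f_\eta(\delta)+3d\delta$ for this $\lambda$.

For $\eta\le1$, a norm bound gives $f_\eta(2)\le K$. Lemma \ref{lem:lower} and $\ell_1(B)\ge0$ give $\ell_0(B+A(c)/(3k))\ge-K$, so \eqref{eq:homogenize} with $\delta=1$ yields $f_\eta(1)\ge-K$. By convexity, for $\delta\le1$,
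\[
f_\eta(\delta)\le f_\eta(0)+\delta\,(f_\eta(2)-f_\eta(1))\le\ell_\eta(B)+K\delta.
\]
Take $\delta=3k\eps$ and let $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NS}]
First consider an injective pencil $L$ as above. The operator $B=Lu_0$ has $F_B=F_L$. For $\eta\le1$, Lemmas \ref{lem:lower} and \ref{lem:upper} with $\eps=\eta^{\alpha/2}/(3k)$ give $\ell_\eta(L)\le\ell_0(L)+K\eta^{\alpha/2}$. In particular, $\ell_0(L)$ is finite. Since $\alpha/2=\beta$,
\[
\frac{\log2}{2}F_L(\eta)\le\frac12\int\log\Big(1+\frac{\eta^2}{\sigma^2}\Big)dF_L(\sigma)=\ell_\eta(L)-\ell_0(L)\le K\eta^\beta.
\]
For $\eta>1$, the bound $F_L(\eta)\le K\eta^\beta$ is trivial.

Next, let $P$ be injective. The pencil of Lemma \ref{lem:lin} is injective, and it has coefficients in $\mathbb Z[i]$ after multiplication by a positive integer at most $K$. By \eqref{eq:sv}, $F_P(\sigma)\le F_L(K\sigma)\le K\sigma^\beta$.

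Finally, let $P\neq0$ be arbitrary. Its rank, the von Neumann dimension of its closed range, is $r=n-F_P(0)$. By Proposition \ref{prop:atiyah}, all submatrices have integer rank. Scan the columns, and keep a column when it raises the rank of those kept so far. Each kept column raises the rank by exactly $1$, and the range of each discarded column lies in the closed range of the kept ones. So we keep $r$ columns, of total rank $r$. Doing the same with their rows gives an injective $r\times r$ submatrix $P'$. By \eqref{eq:sv}, $F_P(\sigma)\le n-r+F_{P'}(\sigma)$. The parameters $S$ and $d$ of $P'$ are no larger than those of $P$, so the claim follows for $\sigma\le1$. It is trivial for $\sigma>1$.
\end{proof}

\subsection{Final Algorithm and Total Complexity}

From now on, $K\ge n$ is fixed to be the constant of Theorem \ref{thm:NS}.

\begin{algorithm}[htbp]
\caption{\textsf{Free-Determinant}$(P,b)$}\label{alg:det}
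\begin{algorithmic}[1]
\State Set $q=\lceil\frac2\beta(b+6+\lceil\log_2(K/\beta)\rceil)\rceil$ and $\eta=2^{-q}$
\State Compute $\tilde\ell_\eta\approx\ell_\eta(P)$ and $\tilde\ell_{\eta/2}\approx\ell_{\eta/2}(P)$ within $2^{-b-4}$ by Theorem \ref{thm:regularized}
\State Let $h$ be the integer nearest to $(\tilde\ell_\eta-\tilde\ell_{\eta/2})/\log2$
\State \textbf{return} $h$ and a rational within $2^{-b-1}$ of $\tilde\ell_\eta-h\log\eta$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<y\le1$. Split the positive singular values at $\sqrt y$ and apply Theorem \ref{thm:NS} to get
\[
0\le\theta_y(P)-F_P(0)\le Ky^{\beta/2}+ny\le2Ky^{\beta/2}.
\]
Hence, for every $0<\eta'\le\eta$,
\[
0\le\ell_{\eta'}(P)-F_P(0)\log\eta'-\log\det P=\int_0^{\eta'}(\theta_y(P)-F_P(0))\frac{dy}y\le\frac{4K}\beta\eta^{\beta/2}\le2^{-b-4}.
\]
Taking $\eta'=\eta$ and $\eta'=\eta/2$, we see that the number rounded in line 3 is within $3\cdot2^{-4}/\log2<1/2$ of the integer $F_P(0)$. So $h=F_P(0)$, and the output is within $2^{-b}$ of $\log\det P$. Since $1/\beta$ and $\log K$ are polynomial in $S$, we have $q=\poly(S,b)$, and Theorem \ref{thm:regularized} gives the running time.

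If $P=P^*$, the same splitting gives
\[
\Big|\frac2\pi\im\Psi_P(\eta)-\Tr{\rm sign}(P)\Big|\le K\eta^{\beta/2}+n\sqrt\eta\le2^{-b-4}.
\]
We compute $\Psi_P(\eta)$ by Theorem \ref{thm:regularized} and use $\Tr\mathbf 1_{(-\infty,0]}(P)=\frac12(n+F_P(0)-\Tr{\rm sign}(P))$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:lin}}\label{app:lin}

\begin{proof}
Start from the constant part $P_0$ of $P$. For each term $a\,y_1\cdots y_r$ with $r\ge1$ in position $(j,l)$, add coordinates $\xi_1,\dots,\xi_r$, and let $\xi_{r+1}$ denote the $l$th original coordinate. Add $a\xi_1$ to row $j$. For each $h\le r$, add the row $\xi_h-y_h\xi_{h+1}$ if $y_h$ is a generator, and the row $y_h^{-1}\xi_h-\xi_{h+1}$ if $y_h$ is the inverse of a generator. The result is a $d\times d$ pencil $L$ in the generators alone.

The block $L_{22}$ on the new coordinates is a diagonal unitary times $I-Q$, where $Q$ is a nilpotent contraction with $Q^d=0$. Hence $\|L_{22}^{-1}\|\le d$. Setting the new rows to zero gives $\xi_1=y_1\cdots y_r\xi_{r+1}$, so $P=P_0-L_{12}L_{22}^{-1}L_{21}$. Both claims now follow from
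\[
L=\begin{pmatrix}I&L_{12}L_{22}^{-1}\\0&I\end{pmatrix}\begin{pmatrix}P&0\\0&I\end{pmatrix}\begin{pmatrix}I&0\\L_{21}&L_{22}\end{pmatrix}.\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:smallball}}\label{app:smallball}

We use two elementary facts. First, $x^*x$ and $xx^*$ have the same distribution for a square matrix $x$ over $\gM$. Taking $x=O^{-1/2}C$ with $O\succ0$ and $C$ square gives
\begin{equation}\label{eq:trace}
\Tr(I+C^*O^{-1}C)^{-1}=\Tr\big[O(O+CC^*)^{-1}\big].
\end{equation}
Second, for an isometry $J$ and a positive invertible $O$, the shorted operator $[O]=(J^*O^{-1}J)^{-1}$ of \cite{Anderson} satisfies
\begin{equation}\label{eq:short}
J[O]J^*\preceq O,\qquad\text{and}\qquad JGJ^*\preceq O\ \Longrightarrow\ G\preceq[O].
\end{equation}
Indeed, $O^{-1/2}J[O]J^*O^{-1/2}$ is a projection. The implication follows by multiplying by $J^*O^{-1}$ on the left and by its adjoint on the right.

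\begin{proof}
Put $\gamma=\eta^{1/(N+2)}$, $t=\Lambda^{1/2}\gamma^{1/4}$ and $Z=B+I_N\otimes z$. We must show $\theta_\eta(Z)\le12Nt$. Since $\theta_\eta(Z)\le N$, we may assume $t<1$. Then $\eta\le\gamma\le t$.

\medskip\noindent\textbf{Step 1: the rescaled equations.}
Let $X=\eta\,\E(\eta^2+ZZ^*)^{-1}$ and $Y=\eta\,\E(\eta^2+Z^*Z)^{-1}$. These are the diagonal blocks of $\E\left(\begin{smallmatrix}\eta&Z\\-Z^*&\eta\end{smallmatrix}\right)^{-1}$, and $\theta_\eta(Z)=\eta\Tr X$. Proposition \ref{prop:free} (part 1) applies with $\Phi(W)={\rm diag}(W_{22},W_{11})$ and gives
\[
X=\E\big(\eta+Y+B(\eta+X)^{-1}B^*\big)^{-1},\qquad Y=\E\big(\eta+X+B^*(\eta+Y)^{-1}B\big)^{-1}.
\]
Define the complex matrices $\omega=\eta+X$ and $\Omega=\omega^{1/2}(\eta+Y)\omega^{1/2}$, and the operators
\[
C=\omega^{1/2}B\omega^{-1/2},\qquad R=(\Omega+CC^*)^{-1},\qquad \gY(O)=(I+C^*O^{-1}C)^{-1}.
\]
The two equations become
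\begin{equation}\label{eq:rescaled}
\E R=I-\eta\omega^{-1},\qquad\Omega=\eta\omega+\E\gY(\Omega).
\end{equation}
In particular, $\E R\preceq I$. Also $\Omega\preceq3I$, because $X\preceq\eta^{-1}I$.

\medskip\noindent\textbf{Step 2: a spectral gap.}
One of the $N+1$ intervals $(\gamma^{-j},\gamma^{-j-1})$, $0\le j\le N$, contains no eigenvalue of $\omega$. The eigenvalues below it contribute at most $N\eta\gamma^{-N}\le Nt$ to $\eta\Tr\omega$. If there are none above it, we are done. Otherwise, let $J:\C^r\to\C^N$ be an isometry onto the spectral subspace above the gap, and put $\omega_1=J^*\omega J$ and $C_1=J^*CJ$. Then
\begin{equation}\label{eq:gap}
\theta_\eta(Z)\le\eta\Tr\omega_1+Nt,\qquad\|CJ-JC_1\|\le\Lambda\gamma^{1/2}=t^2,\qquad J^*(\E R)J\succeq(1-t)I.
\end{equation}
The second inequality holds because $CJ-JC_1=(I-JJ^*)\omega^{1/2}B\omega^{-1/2}J$. The third follows from \eqref{eq:rescaled} and $\omega_1\succeq I$. It remains to prove $\eta\Tr\omega_1\le11Nt$.

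\medskip\noindent\textbf{Step 3: bounding $\Omega$ away from zero.}
For a complex matrix $D\succeq0$, let $\Gamma(D)=\E\gY(\Omega+D)-\E\gY(\Omega)\succeq0$. By \eqref{eq:trace} and $(\Omega+D+CC^*)^{-1}\preceq R$,
\[
\Tr\Gamma(D)\le\Tr[(\Omega+D)R]-\Tr[\Omega R]=\Tr[D\,\E R]\le\Tr D.
\]
So the continuous map $D\mapsto(1-t)\Gamma(D)+t^2I$ preserves the compact convex set $\{D\succeq0:\Tr D\le Nt\}$. Let $D$ be a fixed point, which exists by Brouwer's theorem, and put $O=\Omega+D$. By \eqref{eq:rescaled},
\begin{equation}\label{eq:O}
O\succeq t^2I,\qquad O\succeq\eta\omega+(1-t)\E\gY(O),\qquad\Tr O\le4N.
\end{equation}
Let $O_1=[O]$ and $\gY_1=(I+C_1^*O_1^{-1}C_1)^{-1}$. We compare their traces in two ways.

\medskip\noindent\textbf{Step 4: a lower bound on $\Tr O_1$.}
Write $CJ=JC_1+(CJ-JC_1)$. Young's inequality, \eqref{eq:gap} and $O\succeq t^2I$ give
\[
J^*\gY(O)^{-1}J\preceq I+(1+t)\,C_1^*O_1^{-1}C_1+(1+t^{-1})\,t^2I\preceq(1+2t)\,\gY_1^{-1}.
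\]
By the first part of \eqref{eq:short}, $\gY(O)\succeq J\gY_1J^*/(1+2t)$. We insert this and $\omega\succeq J\omega_1J^*$ into \eqref{eq:O}. The second part of \eqref{eq:short} then gives $O_1\succeq\eta\omega_1+(1-3t)\E\gY_1$. Hence
\begin{equation}\label{eq:lowerO}
\Tr O_1\ge\eta\Tr\omega_1+\Tr\gY_1-3Nt.
\end{equation}

\medskip\noindent\textbf{Step 5: an upper bound on $\Tr O_1$.}
Let $Q=O_1+C_1C_1^*$. By \eqref{eq:short}, \eqref{eq:gap} and Young's inequality,
\[
JQJ^*\preceq O+(1+t)\,CC^*+(1+t^{-1})\,t^4I\preceq(1+t)R^{-1}+D+2t^3I.
\]
Thus $U=R^{1/2}JQ^{1/2}$ satisfies $UU^*-I\preceq tI+R^{1/2}(D+2t^3I)R^{1/2}$. The right side is positive. Its trace is at most $4Nt$, since $\E R\preceq I$ and $\Tr D\le Nt$. Therefore, the positive parts satisfy
\[
\Tr(U^*U-I)_+=\Tr(UU^*-I)_+\le4Nt.
\]
The operator $G=Q^{-1/2}O_1Q^{-1/2}$ satisfies $0\preceq G\preceq I$, and $\Tr G=\Tr\gY_1$ by \eqref{eq:trace}. Since $O_1$ is a complex matrix, the last inequality of \eqref{eq:gap} gives
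\[
(1-t)\Tr O_1\le\Tr[O_1J^*RJ]=\Tr[G\,U^*U]\le\Tr\gY_1+4Nt.
\]
As $\Tr O_1\le\Tr O\le4N$, we get $\Tr O_1\le\Tr\gY_1+8Nt$. Together with \eqref{eq:lowerO}, this proves $\eta\Tr\omega_1\le11Nt$.
\end{proof}

\end{document}
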